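\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath, amsthm, enumerate}
\title{Generators of metabelian groups and commutative rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\M}{\mathrm M}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
We prove that no algorithm computes the smallest number of generators of a finitely presented metabelian group. The same is true for finitely generated commutative rings, for modules over the polynomial ring in $20$ variables, and for prime ideals of the polynomial ring in $27$ variables, with coefficients in $\Z$ or in $\Q$. In each case the answer is known in advance to be one of two consecutive integers. We use analogs of Gasch\"utz's lemma to reduce these problems to projective modules, and we construct a single finitely generated ring over which the generation of projective modules encodes a given recursively enumerable set.

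\vspace{4mm}\noindent{\bf Mathematics Subject Classification (2020).} Primary 20F10, 20F16, 13C10. Secondary 03D35, 13E15, 19A13, 55R25.

\vspace{3mm}\noindent{\bf Keywords:} rank problem, metabelian group, lifting of generators, projective module, undecidability.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The {\bf rank problem} for a class of groups asks for an algorithm which finds the smallest number $d(G)$ of generators of a group $G$ in the class from a presentation of $G$. There is no such algorithm for hyperbolic groups \cite{bms}. Finitely generated metabelian groups are governed by commutative algebra, and a long list of their invariants can be computed \cite{bcr}, but to our knowledge the rank problem for them has remained open. Levitt and Metaftsis \cite{lm} showed that one can decide whether a group $\Z^n\rtimes\Z$ has two generators. For polycyclic groups, $d(G)$ exceeds the number $d(\widehat G)$ of generators required by the finite quotients by at most $1$ (Linnell and Warhurst \cite{lw}; the algorithmic question is discussed by Kassabov and Nikolov \cite{kn}). Noskov \cite{noskov} proved that for metabelian groups this difference is unbounded. We show that the rank problem for finitely presented metabelian groups is undecidable, even among torsion-free linear groups with $d(\widehat G)=40$ and $d(G)\leq 41$.

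The same question can be asked in commutative algebra. The smallest number of ring generators was studied by Pleasants \cite{pleasants} for rings of algebraic integers, and by Kravchenko, Mazur and Petrenko \cite{kmp} for maximal orders in semisimple algebras. Apart from an ambiguity of $1$ at the smallest values, it is given there by a formula involving only finite quotients. For graded modules and homogeneous ideals the number of generators is found by linear algebra. For a general module, the theorem of Forster \cite{forster} determines it from local data up to an error bounded by the dimension of the ring. We show that the exact number cannot be computed for finitely generated commutative rings, nor for modules or ideals over a fixed polynomial ring with coefficients in $\Z$ or $\Q$.

Our starting point is the method of \cite[Section 2]{kmp}, which goes back to Gasch\"utz \cite{gas}. One fixes generators of the quotient by a square-zero ideal, describes their lifts by linear algebra, and shows that the existence of a generating lift does not depend on the generators chosen. In Section 2 we carry this out for some infinite groups and algebras, with Nielsen transformations and cancellation in place of counting. This leaves us with a question about projective modules.

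Section 3 treats the corresponding question about real vector bundles. The ideas in that section are known. Complexes which encode quadratic Diophantine equations appear in the work of \v Cadek, Kr\v c\'al, Matou\v sek, Vok\v r\'\i nek and Wagner \cite{ckmvw}. Manin and Weinberger \cite{mw} used the relation between Euler and Pontryagin classes to prove that immersibility of manifolds is undecidable.

In Section 4 we pass from bundles to modules, following Swan \cite{swan1, swan2} and L\o nsted \cite{lonsted}. Their approximation arguments realize any one isomorphism of bundles over some finitely generated ring. This is not enough for us: the ring has to be written down before we know which of infinitely many equations are solvable. The new step, Theorem~\ref{ring}, is that one finitely generated ring serves for all of them. The main results are Theorem~\ref{groups} and Theorem~\ref{commutative}, proved in Section 5.

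\section{Generators of some split extensions}

Rings and algebras are commutative with $1$, and modules are finitely generated. We write $\mu(M)$ for the smallest number of generators of a module or an ideal $M$, and $r(A,K)$ for the smallest number of generators of a $K$-algebra $A$. The two propositions below are modeled on \cite[Theorems 2.3 and 2.7]{kmp}.

\begin{proposition}\label{liftgroup}
Let $\Gamma$ be a free abelian group with basis $\gamma_1,\ldots,\gamma_m$, and let $R$ be a quotient of $\Z\Gamma$ in which $\gamma_1-1$ is invertible. Let $M$ be an $R$-module and let $G=M\rtimes\Gamma$. A sequence of $k$ generators of $\Gamma$ lifts to a sequence of generators of $G$ if and only if $\mu(M)\leq k-1$. In particular,
\[ d(G)=\max(m,\mu(M)+1).\]
\end{proposition}

\begin{proof}
Nielsen transformations do not affect the existence of a generating lift. They act transitively on the generating $k$-tuples of $\Gamma$, since $\mathrm{GL}_k(\Z)$ acts transitively on the epimorphisms $\Z^k\to\Z^m$. So we may assume that the sequence is $\gamma_1,\ldots,\gamma_k$, where $\gamma_j=1$ for $j>m$.

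A lift has the form $g_j=(u_j,\gamma_j)$ with $u_j\in M$. Conjugation by $v\in M$ adds $(1-\gamma_j)v$ to $u_j$, so it suffices to consider lifts with $u_1=0$. Let $H$ be the subgroup generated by the $g_j$, and let $M_0=Ru_2+\cdots+Ru_k$. Clearly $H\subseteq M_0\rtimes\Gamma$. As $H$ maps onto $\Gamma$, the intersection $H\cap M$ is a submodule of $M$. It contains $g_1g_jg_1^{-1}g_j^{-1}=(\gamma_1-1)u_j$ for all $j$, hence it contains $M_0$. Thus $H=M_0\rtimes\Gamma$, and $H=G$ exactly when $u_2,\ldots,u_k$ generate $M$.
\end{proof}

For algebras we need the cancellation theorem of Bass \cite{bass}.

\begin{theorem}\label{cancel}
Let $R$ be a Noetherian ring of finite Krull dimension. Two projective $R$-modules which have the same class in $K_0(R)$, and whose rank at every prime exceeds $\dim R$, are isomorphic.
\end{theorem}

\begin{proposition}\label{liftring}
Let $K$ be $\Z$ or $\Q$, let $R$ be a smooth $K$-algebra, and let $\Omega=\Omega_{R/K}$. Let $M$ be a projective $R$-module of constant rank greater than $\dim R$, and let $A=R\oplus M$ be the algebra in which $M^2=0$. A sequence of $k$ generators of the $K$-algebra $R$ lifts to a sequence of generators of $A$ if and only if $\mu(\Omega\oplus M)\leq k$. In particular,
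\[ r(A,K)=\max\bigl(r(R,K),\mu(\Omega\oplus M)\bigr).\]
\end{proposition}

\begin{proof}
Let $a=(a_1,\ldots,a_k)$ generate $R$, and let $J$ be the kernel of the corresponding map $K[X_1,\ldots,X_k]\to R$. The gradients at $a$ of the elements of $J$ form a submodule $N$ of $R^k$ with $R^k/N\cong\Omega$. Since $\Omega$ is projective, $N$ is a direct summand of $R^k$.

A lift $a_1+u_1,\ldots,a_k+u_k$ is the same as a linear map $u:R^k\to M$. For every polynomial $F$ we have
\[ F(a_1+u_1,\ldots,a_k+u_k)=F(a)+\sum_{j}\frac{\partial F}{\partial X_j}(a)u_j.\]
Hence the subalgebra generated by the lift maps onto $R$ and meets $M$ in $u(N)$. It is equal to $A$ if and only if $u(N)=M$. In this case $R^k$ maps onto $\Omega\oplus M$.

Conversely, suppose that $\mu(\Omega\oplus M)\leq k$. Then $\Omega\oplus M\oplus E\cong R^k\cong\Omega\oplus N$ for some projective module $E$, and $N\cong M\oplus E$ by Theorem~\ref{cancel}. So there is an epimorphism $N\to M$, and it extends to $R^k$.
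\end{proof}

Over an infinite field, the relation between algebra generators and generators of the module of differentials was studied by Srinivas \cite{srinivas}. For ideals we will use the following observation of Mohan Kumar \cite{mk}.

\begin{lemma}\label{liftideal}
Let $J$ be an ideal of a Noetherian ring $T$, and let $I$ be the ideal of $T[Z]$ generated by $J$ and $Z$. Then $\mu(I)\leq\mu(J/J^2)+1$.
\end{lemma}

\begin{proof}
Suppose that $f_1,\ldots,f_k\in J$ generate $J/J^2$. The image of $J$ in $T/(f_1,\ldots,f_k)$ is equal to its square, so it is generated by an idempotent. Let $e\in J$ represent this idempotent. Then $f_1,\ldots,f_k$ and $e+(1-e)Z$ generate $I$.
\end{proof}

\section{Vector bundles over four dimensional complexes}

For the rest of the paper we fix a recursively enumerable set $\Sigma$ of prime numbers. For a prime $p$ we put
\[ \eps(p)=\begin{cases}2,&\text{if } p\in\Sigma;\\ 3,&\text{if } p\notin\Sigma.\end{cases}\]
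If $\Sigma$ is not recursive, then the function $\eps$ is not computable. In this section we realize $\eps(p)$ as the smallest rank of a vector bundle in a certain stable class.

\begin{lemma}\label{forms}
There are quadratic forms $Q_0,\ldots,Q_s$ with integer coefficients, in some number $r$ of variables, such that a prime $p$ belongs to $\Sigma$ if and only if the system
\begin{equation}\label{system}
Q_0(a)=p,\qquad Q_1(a)=\cdots=Q_s(a)=0
\end{equation}
has a solution $a\in\Z^r$.
\end{lemma}

\begin{proof}
By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{mat}, there is a polynomial $F$ over $\Z$ such that a positive integer $y$ lies in $\Sigma$ if and only if $F(y,z_1,\ldots,z_l)=0$ for some integers $z_j$. Introducing new unknowns for products, we replace this equation by a system of equations of degree at most $2$. We make them homogeneous of degree $2$ by means of a new variable $x$, and obtain forms $Q_1,\ldots,Q_{s-1}$. With four more variables, put
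\[ Q_s=y^2-x^2-v_1^2-v_2^2-v_3^2-v_4^2,\qquad Q_0=xy.\]
A solution of (\ref{system}) has $xy=p$ and $|x|\leq|y|$. After replacing $a$ by $-a$ if necessary, we get $x=1$ and $y=p$, so $p\in\Sigma$. The converse holds because $p^2-1$ is a sum of four squares.
\end{proof}

Consider a wedge of $r$ two dimensional spheres, with inclusions $\iota_1,\ldots,\iota_r$. For each of the forms $Q_j=\sum_{k\leq l}b_{jkl}X_kX_l$ we attach a $4$-cell along the sum of Whitehead products $\sum_{k\leq l}b_{jkl}[\iota_k,\iota_l]$. The resulting complex $W$ is simply connected, $H^2(W,\Z)=\Z^r$, and $H^4(W,\Z)$ is free with a basis $c_0,\ldots,c_s$ dual to the $4$-cells. A class $a\in\Z^r$ defines a map from the wedge to $S^2$. By bilinearity, this map takes the $j$-th attaching map to $Q_j(a)[\iota,\iota]$, where $\iota$ is the identity of $S^2$. The Hopf invariant of $[\iota,\iota]$ is $\pm2$. Hence, for suitable orientations of the cells,
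\begin{equation}\label{square}
a^2=2\sum_{j=0}^sQ_j(a)c_j\qquad\text{for all } a\in H^2(W,\Z).
\end{equation}

We use two families of real vector bundles on $W$. For $a\in H^2(W,\Z)$, let $\lambda(a)$ be the plane bundle underlying the complex line bundle with Chern class $a$. Every plane bundle on $W$ is orientable, hence of this form. Its Stiefel--Whitney and Pontryagin classes are $w_2=a\bmod 2$ and $p_1=a^2$.

The action of unit quaternions on pure quaternions by conjugation is a map $S^3\to\mathrm{SO}(3)$ which generates $\pi_3(\mathrm{SO}(3))\cong\Z$. Let $\theta_n$ be the bundle of rank $3$ on $S^4$ whose clutching function is the $n$-th power of this map. Then $p_1(\theta_n)=4nc$, where $c$ is a generator of $H^4(S^4,\Z)$ (see \cite{dw}). Let $f:W\to S^4$ be a map with $f^*c=c_0$, obtained by collapsing the complement of the open $4$-cell which corresponds to $Q_0$. For $t\geq1$ put $\eta_t=f^*\theta_{2t}$. Thus
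\begin{equation}\label{classes}
w_2(\eta_t)=0,\qquad p_1(\eta_t)=8tc_0.
\end{equation}
Two bundles are {\bf stably equivalent} if they become isomorphic after adding trivial bundles, possibly of different ranks.

\begin{proposition}\label{bundles}
Let $p$ be a prime.
\begin{enumerate}[\rm (i)]
\item If $p\in\Sigma$, then $\eta_p$ is the sum of a trivial line bundle and a bundle $\lambda(b)$.
\item Every bundle stably equivalent to $\eta_p$ has rank at least $\eps(p)$.
\end{enumerate}
\end{proposition}

\begin{proof}
A bundle of rank $3$ on $W$ with $w_2=0$ is trivial on the $2$-skeleton. It is therefore pulled back from the quotient of $W$ by this skeleton, which is a wedge of $4$-spheres. Bundles of rank $3$ on the wedge are determined by $p_1$, and the quotient map induces an isomorphism on $H^4$. So bundles of rank $3$ on $W$ with $w_2=0$ are determined by $p_1$. If $a$ solves (\ref{system}), then $\lambda(2a)$ has $w_2=0$ and $p_1=4a^2=8pc_0$ by (\ref{square}). Comparing with (\ref{classes}), we get (i).

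Let $\zeta$ be stably equivalent to $\eta_p$. Then $w_2(\zeta)=0$ and $p_1(\zeta)=8pc_0\neq0$, so the rank of $\zeta$ is at least $2$. If it equals $2$, then $\zeta\cong\lambda(2a)$ for some $a$, and $4a^2=8pc_0$. By (\ref{square}), $a$ solves (\ref{system}), so $p\in\Sigma$. This proves (ii).
\end{proof}

\section{Projective modules over \'etale algebras}

We begin with an algebraic version of the bundles $\theta_n$. Let
\[ B=\Z[1/2][z_0,\ldots,z_4]/(z_0^2+\cdots+z_4^2-1),\qquad \sigma=1+z_0,\quad\tau=1-z_0.\]
The quaternion $q=z_1+z_2\mathbf i+z_3\mathbf j+z_4\mathbf k$ has norm $\sigma\tau$. Let $g\in\M_3(B)$ be the matrix of the map $v\mapsto qv\bar q$ on pure quaternions, so that $\det g=(\sigma\tau)^3$. For $n\geq0$ define
\[ \Theta_n=g^nB^3+\sigma^{3n}B^3\subseteq B^3.\]

\begin{lemma}\label{sphere}
\begin{enumerate}[\rm (i)]
\item $\Theta_n$ is projective of rank $3$, and the corresponding bundle on $S^4$ is $\theta_n$.
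\item $[\Theta_n]-3=n([\Theta_1]-3)$ in $K_0(B)$.
\item One can compute from $n$ an idempotent in $\M_6(B)$ whose image is isomorphic to $\Theta_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Theta_n[1/\sigma]=B[1/\sigma]^3$. Since $(\sigma\tau)^{3n}B^3\subseteq g^nB^3$, we also have $\Theta_n[1/\tau]=g^nB[1/\tau]^3$. As $\sigma+\tau=2$ is a unit, $\Theta_n$ is locally free, with transition function $g^n$. On the equator $z_0=0$ this is the clutching function of $\theta_n$, which proves (i).

The module $\Theta_n/\Theta_{n+1}$ is killed by a power of $\sigma$, so it does not change when $\tau$ is inverted. Hence it is isomorphic to $B[1/\tau]^3/gB[1/\tau]^3$ for every $n$. Schanuel's lemma gives $\Theta_{n+1}\oplus\Theta_0\cong\Theta_n\oplus\Theta_1$, and (ii) follows since $\Theta_0=B^3$.

For (iii), find $\alpha,\beta\in\Z[1/2][z_0]$ with $\alpha\tau^{3n}+\beta\sigma^{3n}=1$. The epimorphism $B^3\oplus B^3\to\Theta_n$ given by $(v,w)\mapsto g^nv+\sigma^{3n}w$ has the section $u\mapsto(\alpha\tau^{3n}g^{-n}u,\beta u)$. The composition of these two maps is the required idempotent.
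\end{proof}

The conclusions of Section 3 depend only on the homotopy type of $W$. So we may replace $W$ by a finite simplicial complex of dimension $4$, and embed it in $\RR^9$. Let $C(W)$ be the ring of real continuous functions on $W$. Projective $C(W)$-modules correspond to real vector bundles on $W$ \cite{swan1}. If a ring is given with a homomorphism to $C(W)$, then a projective module $M$ over it defines a bundle, which we denote by $M(W)$.

A {\bf model} is an \'etale $\Z[x_1,\ldots,x_9]$-algebra $R$ together with a ring homomorphism $R\to C(W)$ which sends $x_1,\ldots,x_9$ to the coordinate functions. A model is finitely generated and smooth over $\Z$, its dimension is at most $10$, and $\Omega_{R/\Z}$ is free of rank $9$. The following operations produce new models from a model $R$.
\begin{itemize}
\item We may invert an element which has no zeros on $W$, for example a non-zero integer. We call this a {\bf localization} of the model.
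\item Suppose that $\chi\in R[T]$ is monic, and that $\nu\in C(W)$ is a simple root of $\chi$ at every point of $W$. Then $(R[T]/(\chi))[1/\chi']$ is a model, with $T\mapsto\nu$. We say that it is obtained by {\bf adjoining} $\nu$.
\end{itemize}
A model is a regular ring, hence a finite product of domains. Since $W$ is connected, one of these domains is a localization of the model. We write $R[i]$ for $R[T]/(T^2+1)$. Invertible $R[i]$-modules define complex line bundles on $W$.

\begin{lemma}\label{model}
There is a model $R_0$ with the following properties.
\begin{enumerate}[\rm (i)]
\item There is a homomorphism $B\to R_0$ such that the induced map $W\to S^4$ is homotopic to $f$.
\item There are invertible $R_0[i]$-modules $L_1,\ldots,L_r$, each generated by three elements, whose Chern classes form the standard basis of $H^2(W,\Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with $\Z[1/2][x_1,\ldots,x_9]$ and invert integers whenever needed. By the Weierstrass theorem there is a polynomial map $\varphi:\RR^9\to\RR^5$ with rational coefficients such that $|\varphi-f|<1$ on $W$. Adjoin the positive root $\nu$ of $T^2-|\varphi|^2$. Then $\varphi/\nu$ defines a homomorphism as in (i).

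As $\dim W=4$, every complex line bundle on $W$ is pulled back from $\CC P^2$. So it is the image of a continuous family of Hermitian projections of rank one in $\M_3(\CC)$. Approximate this family closely by a Hermitian matrix $h$ with entries in $\Q[i][x_1,\ldots,x_9]$. At each point of $W$ the matrix $h$ has a simple eigenvalue $\kappa$ close to $1$, and the corresponding eigenlines form a bundle isomorphic to the given one. The characteristic polynomial $\chi$ of $h$ has coefficients in $\Q[x_1,\ldots,x_9]$, so we may adjoin $\kappa$. Write $\chi(T)=(T-\kappa)\chi_1(T)$. Then $\chi_1(h)$ is the adjugate of $\kappa-h$, and $\chi_1(h)/\chi'(\kappa)$ is an idempotent of trace $1$ which projects onto the eigenlines. Its image is an invertible module with three generators which defines the given bundle. Doing this for $r$ line bundles, we get (ii).
\end{proof}

The next lemma is the approximation argument of \cite{swan2}.

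\begin{lemma}\label{approx}
Let $M,M'$ be projective modules over a model $R$. If $M(W)\cong M'(W)$, then $M$ and $M'$ become isomorphic over a localization of the model.
\end{lemma}

\begin{proof}
Let $M$ and $M'$ be the images of idempotent matrices $e$ and $e'$. There are matrices $u=e'ue$ and $v=eve'$ over $C(W)$ with $vu=e$ and $uv=e'$. Approximate them by matrices over $\Q[x_1,\ldots,x_9]$, and multiply these by $e$ and $e'$ on the appropriate sides. After inverting an integer, we obtain matrices $u_1=e'u_1e$ and $v_1=ev_1e'$ over $R$ such that $v_1u_1+1-e$ and $u_1v_1+1-e'$ are close to the identity on $W$. Their determinants have no zeros on $W$, so we may invert them. Then $v_1u_1$ is an automorphism of $M$ and $u_1v_1$ is an automorphism of $M'$. Hence $u_1:M\to M'$ is an isomorphism.
\end{proof}

For an $R_0$-algebra $R$ and $t\geq1$ we put $E_t=\Theta_{2t}\otimes_BR$. If $R$ is a localization of the model $R_0$, then $E_t(W)\cong\eta_t$.

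\begin{theorem}\label{ring}
There is a localization $R$ of the model $R_0$ such that
\begin{enumerate}[\rm (i)]
\item for every $p\in\Sigma$ there is a projective $R$-module $L$ of rank $2$ with $[E_p]=[L]+1$ in $K_0(R)$;
\item $R$ is a domain generated by $20$ elements as a ring.
\end{enumerate}
\end{theorem}

\begin{proof}
For $a\in\Z^r$, let $L(a)$ be the invertible $R_0[i]$-module $L_1^{\otimes a_1}\otimes\cdots\otimes L_r^{\otimes a_r}$, considered as an $R_0$-module. It is projective of rank $2$, and $L(a)(W)\cong\lambda(a)$. Let $\Phi$ be the subgroup of $K_0(R_0)$ generated by $1$, by all the classes $[E_t]$, and by all the classes $[L(a)]$.

We claim that $\Phi$ is finitely generated. Three generators of $L_j$ give an epimorphism from the sum of three copies of $L_j^{-1}$ onto $R_0[i]$. Its Koszul complex is exact, so
\[ (1-[L_j]^{-1})^3=0\quad\text{in } K_0(R_0[i]).\]
It follows that the subring of $K_0(R_0[i])$ generated by all $[L_j]^{\pm1}$ is spanned over $\Z$ by $3^r$ elements. Restriction of scalars is an additive map $K_0(R_0[i])\to K_0(R_0)$, and the image of this subring contains all $[L(a)]$. By Lemma~\ref{sphere}(ii), all $[E_t]$ lie in the span of $1$ and $[E_1]$. This proves the claim.

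Consequently, the kernel $\Phi_0$ of the natural map $\Phi\to K_0(C(W))$ is finitely generated. Each of its generators can be written as $[M]-[M']$ with $M(W)\cong M'(W)$, after adding the same free module to $M$ and $M'$. By finitely many applications of Lemma~\ref{approx}, there is a localization $R$ of $R_0$ such that all of $\Phi_0$ maps to zero in $K_0(R)$. If $p\in\Sigma$, then Proposition~\ref{bundles}(i) shows that $[E_p]-[L(b)]-1\in\Phi_0$ for some $b$. So (i) holds for $R$ and for all its localizations.

We may therefore assume that $R$ is a domain. A smooth affine variety of dimension $n$ over an infinite field has a closed embedding in the affine space of dimension $2n+1$ (see \cite{srinivas}). Hence $R\otimes\Q$ is generated as a $\Q$-algebra by $19$ elements of $R$. For a suitable integer $D>0$, these elements and $1/D$ generate the ring $R[1/D]$, and we replace $R$ by this ring.
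\end{proof}

\begin{corollary}\label{count}
Let $R$ be as in Theorem~\ref{ring}, and let $R'$ be a Noetherian $R$-algebra such that the map $R\to C(W)$ extends to $R'$. Let $p$ be a prime, and let $M$ be a projective $R'$-module of constant rank $\rho>\dim R'$ such that $M\oplus(E_p\otimes_RR')$ is stably free. Then
\[\mu(M)=\rho+\eps(p).\]
\end{corollary}

\begin{proof}
Let $E$ be the module $L$ of Theorem~\ref{ring}(i) if $p\in\Sigma$, and let $E=E_p$ otherwise. Then $M\oplus(E\otimes_RR')$ is stably free of rank $\rho+\eps(p)$. It is free by Theorem~\ref{cancel}, so $\mu(M)\leq\rho+\eps(p)$.

If $M$ has $k$ generators, then $M\oplus N\cong(R')^k$ for some projective module $N$ of rank $k-\rho$. The bundle $N(W)$ is stably equivalent to $\eta_p$, so $k-\rho\geq\eps(p)$ by Proposition~\ref{bundles}(ii).
\end{proof}

\section{Metabelian groups and commutative rings}

To obtain finite presentations we use the following criterion of Bieri and Strebel \cite{bs}.

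\begin{theorem}\label{tame}
Let $\Gamma$ be a finitely generated abelian group and let $M$ be a finitely generated $\Z\Gamma$-module. Suppose that for every non-zero homomorphism $v:\Gamma\to\RR$ there is an element $\xi\in\Z\Gamma$ acting on $M$ as the identity, such that $v$ is either positive on the whole support of $\xi$ or negative on the whole support of $\xi$. Then $M\rtimes\Gamma$ is finitely presented.
\end{theorem}

The following notation is used throughout this section.
\begin{itemize}
\item $R$ is the ring of Theorem~\ref{ring}.
\item $y_1,\ldots,y_{20}$ are ring generators of $R$. Adding large integers to them, we assume that they are positive on $W$.
\item $e_t\in\M_6(R)$ is the idempotent with image isomorphic to $E_t$ given by Lemma~\ref{sphere}(iii).
\item $M_t=R^{40}/e_tR^6$, where $R^6$ is spanned by the first six basis vectors of $R^{40}$.
\end{itemize}
Thus $M_t$ is projective of rank $37$, and $M_t\oplus E_t\cong R^{40}$.

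A presentation of $R$ on the generators $y_j$, together with the images in $R$ of the generators of $B$, is a finite amount of data which depends only on $\Sigma$. It can be built into an algorithm, so it does not matter whether the choices in Section 4 are effective. With these data, the entries of $e_t$ can be computed from $t$ as polynomials in the $y_j$.

\begin{theorem}\label{groups}
For every recursively enumerable set $\Sigma$ of primes there is an algorithm which takes a prime $p$ to a finite presentation of a metabelian group $G_p$ such that
\[ d(G_p)=\begin{cases}40,&\text{if } p\in\Sigma;\\ 41,&\text{if } p\notin\Sigma.\end{cases}\]
The groups $G_p$ are torsion-free and linear over $\CC$. They all have abelianization $\Z^{40}$, they all have the same finite quotients, and $d(\widehat G_p)=40$. In particular, the rank problem for finitely presented metabelian groups is undecidable.
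\end{theorem}

\begin{proof}
Let $R'$ be obtained from $R$ by inverting all $y_j$ and all $1+y_j$ (the use of such pairs is due to Baumslag \cite{baumslag}). These elements are positive on $W$, so $R'$ is a localization of the model $R$. Let $\Gamma$ be free abelian with basis $\gamma_1,\ldots,\gamma_{40}$. We make $R'$ a quotient of $\Z\Gamma$ by
\[ \gamma_j\mapsto1+y_j,\qquad\gamma_{20+j}\mapsto y_j\qquad(1\leq j\leq20).\]
The image of $\gamma_1-1$ is the unit $y_1$. Put $M_p'=M_p\otimes_RR'$ and $G_p=M_p'\rtimes\Gamma$. Corollary~\ref{count} gives $\mu(M_p')=37+\eps(p)$. By Proposition~\ref{liftgroup}, $d(G_p)=38+\eps(p)$, as required.

Next we show that the group $F=(R')^{40}\rtimes\Gamma$ is finitely presented. Let $v:\Gamma\to\RR$ be non-zero, and choose $j\leq 20$ such that $v(\gamma_j)$ and $v(\gamma_{20+j})$ are not both zero. Among the values of $v$ at $1,\gamma_j,\gamma_{20+j}$, either the smallest or the largest is attained only once. Divide the relation $1-\gamma_j+\gamma_{20+j}=0$, which holds in $R'$, by the corresponding term. We get a relation $1=\xi$ with $\xi$ as in Theorem~\ref{tame}. Hence $F$ is finitely presented.

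Fix a finite presentation of $F$ whose generators are the $\gamma_j$ and the basis vectors of $(R')^{40}$. The six columns of $e_p$ can be written as words in these generators, effectively in $p$. Adding these words as relators gives a presentation of $G_p$.

Since $R'$ is a finitely generated domain of characteristic $0$, it embeds in $\CC$, and $M_p'$ embeds in $\CC^{37}$. So $G_p$ is torsion-free and embeds in the linear group $(\CC^{37}\rtimes\CC^\times)\times\Gamma$. Its abelianization is $\Gamma$, because $(\gamma_1-1)M_p'=M_p'$. Every finite quotient of $G_p$ is a quotient of $(M_p'/\mathfrak aM_p')\rtimes\Gamma$ for some ideal $\mathfrak a$ of finite index in $R'$. The module $M_p'/\mathfrak aM_p'$ is free of rank $37$ over the finite ring $R'/\mathfrak a$. So this group does not depend on $p$, and it has $40$ generators by Proposition~\ref{liftgroup}. As $G_p$ maps onto $(\Z/2\Z)^{40}$, we get $d(\widehat G_p)=40$.

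The last assertion follows by taking for $\Sigma$ a set which is not recursive.
\end{proof}

In the next theorem modules and algebras are given by finite presentations, and ideals by finite lists of generators.

\begin{theorem}\label{commutative}
Let $K$ be $\Z$ or $\Q$. There is no algorithm which decides
\begin{enumerate}[\rm (i)]
\item whether $\mu(M)=39$, for a module $M$ over $K[X_1,\ldots,X_{20}]$ with $\mu(M)\in\{39,40\}$;
\item whether $r(A,K)=48$, for a commutative $K$-algebra $A$ with $r(A,K)\in\{48,49\}$;
\item whether $\mu(I)=17$, for a prime ideal $I$ of $K[X_1,\ldots,X_{27}]$ of height $15$, with quotient smooth over $K$ and with $\mu(I)\in\{17,18\}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Sigma$ be non-recursive. A subscript $K$ will denote the tensor product with $K$ over $\Z$. The map $R\to C(W)$ extends to $R_K$, and $R_K$ is a quotient of $K[X_1,\ldots,X_{20}]$. All the objects constructed below have presentations which are read off from $e_p$ and from the fixed presentation of $R$.

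By Corollary~\ref{count}, $\mu(M_{p,K})=37+\eps(p)$. This proves (i).

Let $A_p=R_K\oplus M_{p,K}$, with zero multiplication on the second summand. The module $\Omega_{R_K/K}$ is free of rank $9$, so Corollary~\ref{count} gives $\mu(\Omega_{R_K/K}\oplus M_{p,K})=46+\eps(p)$. Since $r(R_K,K)\leq20$, Proposition~\ref{liftring} shows that $r(A_p,K)=46+\eps(p)$. This proves (ii).

Let $U$ be the symmetric algebra of the $R_K$-module $E_{p,K}$. It is a domain, smooth of relative dimension $12$ over $K$, and $\dim U\leq13$. The augmentation $U\to R_K$ extends the map $R\to C(W)$ to $U$. The algebra $U$ is the quotient of a polynomial ring in six variables over $R_K$ by the linear forms given by the columns of $1-e_p$. Hence $U=K[X_1,\ldots,X_{26}]/J$ for an ideal $J$ which can be computed from $p$. By smoothness,
\[ J/J^2\oplus\Omega_{U/K}\cong U^{26},\qquad\Omega_{U/K}\cong U^9\oplus(E_p\otimes_RU).\]
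So Corollary~\ref{count} applies to the projective $U$-modules $J/J^2$ and $J/J^2\oplus U$, which have ranks $14$ and $15$. Let $I_p$ be the ideal of $K[X_1,\ldots,X_{27}]$ generated by $J$ and $X_{27}$. It is prime of height $15$, the quotient by it is $U$, and $I_p/I_p^2\cong J/J^2\oplus U$. By Lemma~\ref{liftideal},
\[ 15+\eps(p)=\mu(I_p/I_p^2)\leq\mu(I_p)\leq\mu(J/J^2)+1=15+\eps(p).\]
This proves (iii).
\end{proof}

\begin{remark}
No attempt was made to minimize the constants in Theorems~\ref{groups} and~\ref{commutative}. The groups $G_p$ have infinite Hirsch length, so Theorem~\ref{groups} says nothing about polycyclic groups.
\end{remark}

\begin{example}
For maximal orders $\Lambda$ in rational quaternion algebras, the numbers of generators of the direct powers $\Lambda^m$ are given, for all large $m$, by simple inequalities (see the last example in \cite{kmp}). In higher dimension the analogous sequence can fail to be computable already for a module. Take $P=M_1$. By Lemma~\ref{sphere}(ii) we have $[E_p]-3=p([E_1]-3)$, so $P^p\oplus E_p$ is stably free. Corollary~\ref{count} gives
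\[\mu(P^p)=37p+\eps(p)\]
for every prime $p$. Thus the set $\Sigma$ can be recovered from the numbers of generators of the direct powers of one projective module over a smooth domain.
\end{example}

All our lower bounds come from real points, and the proofs do not apply to rings in which $-1$ is a sum of squares.

\begin{question}
Can the smallest number of generators of a polynomial ideal be computed when the field of coefficients is $\overline{\Q}$ or a finite field?
\end{question}

\end{document}
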